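# Ancient Solutions to Mean Curvature Flow from Area-Minimizing Quadratic Cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ancient mean curvature flows in $\mathbb R^{n+1}$, $n\ge7$, whose blow-down is an area-minimizing quadratic cone of multiplicity one, such as the Simons cone. No symmetry, smoothness, one-sidedness or sign of the mean curvature is assumed. Up to similarities, such a flow is the static cone, one of the two static Hardt–Simon hypersurfaces, or one of two further flows, which we construct. These two are mean convex, nonconvex and not solitons. As an application, if such a cone is a tangent flow of a closed embedded flow at its first singular time, then that tangent flow is unique, and every smooth nonflat blow-up limit at the point is a static Hardt–Simon hypersurface.

## 1. Introduction

A tangent flow records only the coarse shape of a singularity of mean curvature flow. The finer shape is described by the ancient solutions which have that tangent flow as their blow-down. For round cylinders the list of these solutions is now complete, by work of Bamler and Lai [BL] following [ADS, BC, CHH] and many others.

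Minimal hypersurfaces are a second source of ancient solutions. Mramor and Payne [MP] showed that many unstable minimal hypersurfaces emit mean convex, nonconvex ancient flows which are not solitons. Larger families were built by Han [H] and by Choi, Huang and Lee [CHL], in analogy with the compact theory of Choi and Mantoulidis [CM]. Three questions are raised at the end of [MP]:

- How far is an ancient flow determined by the minimal hypersurface from which it comes?
- Can nonconvex flows of this kind model singularities?
- Must an eternal blow-up limit be a soliton?

We answer the corresponding questions for the minimal hypersurfaces best known as singularity models, those asymptotic to quadratic cones. These are stable, so the construction of [MP] does not apply to them.

Let $p,q\ge1$ and $n=p+q+1$. Write $X=(x,y)\in\mathbb R^{p+1}\times\mathbb R^{q+1}$ and $r=|X|$, and put
$$\mathbf C=\{q|x|^2=p|y|^2\},\qquad G=O(p+1)\times O(q+1).$$
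We assume throughout that $\mathbf C$ is area-minimizing. This means that $n\ge8$, or that $n=7$ and $p,q\ge2$. Let $\gamma\in[-2,-1)$ be the larger root of $\gamma(\gamma+n-2)+n-1=0$, and set
$$\kappa=1-\gamma\in(2,3].$$
Each side of $\mathbf C$ is foliated by the dilates of a smooth $G$-invariant minimal hypersurface [BDG, HS]. We call these hypersurfaces $S_+\subset\{p|y|^2>q|x|^2\}$ and $S_-$. Velázquez [V] constructed singularities with tangent flow $\mathbf C$ (for $p=q$) whose type II blow-up is one of them; see also [GS, S1, L].

Our first theorem gives the only nonstatic examples.

**Theorem 1.1.** *There is a smooth ancient solution $\mathcal N^+$, with slices $N^+_t=\{|y|=U(|x|,t)\}$ for $t<0$ and with blow-down $\mathbf C$, such that*

1. *$U_t<0$ everywhere, and $U(0,t)\to0$ as $t\to0$;*
2. *$|t|^{-1/\kappa}N_t^+\to S_+$ locally smoothly as $t\to-\infty$;*
3. *every slice meets both sides of $\mathbf C$.*

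*Exchanging the roles of $x$ and $y$ gives a second solution $\mathcal N^-$.*

These flows are mean convex. They are nonconvex, because their slices are asymptotic to $\mathbf C$, and they are not solitons, by (1) and (2). They drift slowly through the minimal foliation and then pinch at the origin.

In the main theorem, a *flow* is a unit-regular integral Brakke flow of finite entropy. This class contains smooth flows with bounded area ratios, and all their limits.

**Theorem 1.2.** *Let $\mathcal M$ be an ancient flow in $\mathbb R^{n+1}$, one of whose blow-downs is the static cone $\mathbf C$ with multiplicity one. After a translation in space and time and a parabolic dilation, $\mathcal M$ is the static flow $\mathbf C$, $S_+$ or $S_-$, or it coincides with $\mathcal N^+$ or $\mathcal N^-$ for as long as both are defined.*

**Corollary 1.3.** *Such a flow is static in each of the following cases: it is smooth and eternal; it lies on one side of $\mathbf C$ for $t\ll0$; or it meets a fixed ball at a sequence of times tending to $-\infty$.*

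| Blow-down | Flows considered | Complete list |
|---|---|---|
| Round cylinder | all | cylinders, ovals, bowls and flying wings, times $\mathbb R^k$ [BL] |
| $\mathbf C$ | static | $\mathbf C$, $S_\pm$ [SS, Ma] |
| $\mathbf C$ | all | $\mathbf C$, $S_\pm$, $\mathcal N^\pm$ (Theorem 1.2) |

Our last theorem shows that the blow-up limits found by Velázquez are the only possible ones. In particular, $\mathcal N^\pm$ do not model first singularities with tangent flow $\mathbf C$.

**Theorem 1.4.** *Let $(M_t)_{0\le t<T}$ be a smooth flow of closed embedded hypersurfaces. Suppose that one tangent flow at $(X_0,T)$ is $\mathbf C$ with multiplicity one. Then the following hold.*

1. *The tangent flow is unique, and $X_0$ is an isolated singular point at time $T$.*
2. *Let $(X_k,t_k)\to(X_0,T)$ with $t_k<T$, and let $r_k\to0$. Any limit of the rescalings by $r_k^{-1}$ about $(X_k,t_k)$ is empty, or is static of multiplicity one. In the second case it is a hyperplane or is similar to $\mathbf C$, $S_+$ or $S_-$.*
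3. *A limit similar to $S_+$ or $S_-$ does occur.*

Theorem 1.2 is the parabolic version of the theorem of Simon and Solomon [SS]. Ancient flows asymptotic to quadratic cones were recently studied by Park [P]. To our knowledge that work concerns smooth flows on one side of the cone, so the one-sided case of Corollary 1.3 overlaps with it. Stolarski [S2] proved uniqueness of the tangent flow, and the existence of a Hardt–Simon limit, when the mean curvature is bounded. Theorem 1.4 needs no such bound.

Several tools come from the elliptic theory. Measuring distance to the cone by the leaves which trap a hypersurface is the method of Edelen and Spolaor [ES]. The three-scale inequality is modelled on [AA, Si], and strict supersolutions on the leaves appear in [Sz]. The parabolic problem has an extra mode, $r^\gamma(t+cr^2)$, which changes sign and moves the flow across the foliation. It lies just below the modes used by Velázquez, and it produces $\mathcal N^\pm$.

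## 2. Preliminaries

### 2.1. Flows and the foliation

We identify a flow with its support and write $M_t$ for its slices. We use these standard facts [B, I, W1, W2, SW, HW].

- **(F1)** Flows of bounded entropy subconverge, and their supports converge locally. Where the limit is smooth with multiplicity one, the convergence is smooth, uniformly up to the final time.
- **(F2)** Let smooth hypersurfaces $\Gamma_t$ divide a closed ball. Suppose their normal velocity is at least $\vec H\cdot\nu$, where $\nu$ points away from one of the sides. A flow which starts strictly on that side, and avoids $\Gamma_t$ on the boundary sphere, stays on that side.
- **(F3)** A flow supported in a connected smooth flow, with multiplicity one on an open part of every slice, equals that smooth flow.
- **(F4)** A flow which agrees at some time with a smooth flow of bounded curvature and uniform tubular neighborhood continues to agree with it while those bounds last.

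Let $\nu$ be the normal of $\mathbf C$ pointing towards $S_+$. We normalize $S_\pm$ so that outside a compact set they are normal graphs over $\mathbf C$ of $\pm r^\gamma+O(r^{\gamma-c})$, with $c>0$ and with the corresponding derivative bounds [HS, ES]. Put $S_0=\mathbf C$ and $S_s=|s|^{1/\kappa}S_{\operatorname{sign}s}$. Define
$$\Lambda(X)=s\quad\text{for }X\in S_s,$$
and orient all leaves towards increasing $\Lambda$. The function $\Lambda$ is homogeneous of degree $\kappa$, and $|\nabla\Lambda|\le Cr^{-\gamma}$. At signed distance $u$ from $\mathbf C$ we have $\Lambda=ur^{-\gamma}(1+o(1))$ as $u/r\to0$. By (F2), the restriction of $\Lambda$ to a flow obeys the parabolic maximum principle.

A flow is *graphical* in a region if there it is the multiplicity-one normal graph over $\mathbf C$ of a function $u$ with $\|u\|/r$ small, where $\|u\|=|u|+r|\nabla u|+r^2|\nabla^2u|$. We always write $v=r^{-\gamma}u$. Put $m=n+2\gamma\ge3$, and let $\Sigma$ be the link of $\mathbf C$. Then
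$$\mathcal Hv:=v_t-v_{rr}-\frac{m-1}{r}v_r-\frac1{r^2}\Delta_\Sigma v=r^{-\gamma}Q(u),\tag{2.1}$$
where $Q(0)=0$ and $|Q(u_1)-Q(u_2)|\le Cr^{-3}(\|u_1\|+\|u_2\|)\|u_1-u_2\|$. For $0<a<1$,
$$\mathcal H\,r^{-a}=a(m-2-a)\,r^{-a-2}>0.\tag{2.2}$$

For $t<0$ put $\rho=(r^2+|t|)^{1/2}$, and let $P_R=B_R\times(-R^2,0)$. An estimate holds *in the outer region* if, for every $\theta>0$, it holds on $\{r\ge\theta\rho\}$ for large $\rho$, with constants depending on $\theta$.

**Lemma 2.1.** *There is $K$ with the following property. Suppose that $|\Lambda|\le s\le(R/K)^\kappa$ on $\mathcal M\cap(B_R\times(t_0,t_1))$, and that $\mathcal M$ is graphical on $\{R/2<r<R\}$ during this time. Then $\mathcal M$ is graphical on $\{Ks^{1/\kappa}<r<3R/4\}$ for $t_0+R^2/2<t<t_1$. There $\|u\|\le Csr^\gamma$, with the corresponding bounds on higher derivatives.*

*Proof.* We pass from $\{\ell<r<2\ell\}$ to $\{\ell/2<r<\ell\}$, giving up a time $\ell^2/2$. If this step failed along a sequence with $s/\ell^\kappa\to0$, the rescaled flows would converge to a flow supported in $\mathbf C$. The limit has multiplicity one by (F3), and (F1) gives a contradiction. The bounds are Schauder estimates for (2.1). ∎

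### 2.2. Barriers near the vertex

Let $L=\Delta+|A|^2$ on $S_\pm$. The function $J=|X\cdot\nu|$ is comparable to $r^\gamma$ and satisfies $LJ=0$. Hence $L(Jf)=J^{-1}\operatorname{div}(J^2\nabla f)$ for every $f$.

For $G$-invariant functions this is an ordinary differential operator, with a weight asymptotic to a multiple of $r^{m-1}$. Two integrations from the axis give $f\ge0$ with $L(Jf)=J$ and $|\nabla^kf|\le Cr^{2-k}$.

Let $\Gamma$ be the normal graph of $-\eta Jf$ over $S_\pm\cap B_\ell$, where $\ell\ge1$ and $\eta\ell^2$ is small. The mean curvature of a graph $w$ is $Lw+O(r^{-3}\|w\|^2)$. Therefore, on $\Gamma$,
$$\pm1-C\eta\ell^2\le\Lambda\le\pm1,\qquad \tfrac12J\le|X\cdot\nu|\le2J,\qquad \vec H\cdot\nu\le-\tfrac12\eta J.\tag{2.3}$$
Every upper bound for $\Lambda$ proved below has a counterpart for $-\Lambda$, obtained by exchanging $x$ and $y$.

**Lemma 2.2.** *There are $\varepsilon_0$ and $K_0$ with the following property. Suppose that during $[t-jK_0R^2,t]$ a flow satisfies $|\Lambda|\le s\le\varepsilon_0R^\kappa$ in $\bar B_R$ and $|\Lambda|\le s'$ on $\partial B_R$. Then $|\Lambda|\le\max\{2^{-j}s,5s'\}$ on $M_t\cap B_R$.*

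*Proof.* By iteration it suffices to prove $\Lambda\le s/2$ when $j=1$ and $s'<s/4$. Take $\Gamma$ over $S_+$ with $\ell=2R(s/2)^{-1/\kappa}$ and $\eta=c_0\ell^{-2}$. Here $c_0$ is a constant so small that (2.3) holds and $\Lambda>1/2$ on $\Gamma$.

Let $\lambda(t)^\kappa$ decrease from $2s$ to $s/2$, with $(\lambda^2)'=-\eta/4$. This takes a time $K_0R^2$, where $K_0$ depends only on $c_0$ and $\kappa$. By (2.3), the normal velocity of $\lambda\Gamma$ is at least $-\eta J/(4\lambda)$, which exceeds $\vec H\cdot\nu$.

On $\lambda\Gamma$ we have $\Lambda>s$ initially, $\Lambda>s/4$ always, and $\Lambda\le s/2$ at the end. Now apply (F2). ∎

**Corollary 2.3.** *Let $\mathcal M$ be ancient, with $|\Lambda|\le C\rho^{\mu_0}$ for $\rho\ge1$ and some $\mu_0<\kappa$. If $|\Lambda|\le C\rho^\mu$ in the outer region, then $|\Lambda|\le C'\rho^\mu$ for all $\rho\ge1$.*

*Proof.* Let $F(R)$ be the supremum of $|\Lambda|$ on $\mathcal M\cap\{R\le\rho\le2R\}$. Given $j$, apply Lemma 2.2 with radius $\theta R$, where $\theta$ is small and $jK_0\theta^2\le1$. For large $R$ this gives
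$$F(R)\le C_jR^\mu+2^{-j}\max\{F(R/2),F(R),F(2R)\}.$$
Fix $j>|\mu|+\kappa+1$. For each $\eta>0$ the quantity $\sup_{R\ge1}F(R)/(R^\mu+\eta R^\kappa)$ is finite, and the inequality bounds it independently of $\eta$. ∎

**Lemma 2.4.** *For an ancient flow and a closed ball $B$, the supremum of $\Lambda$ over all times in $B$ equals its supremum over all times on $\partial B$.*

*Proof.* Call the two suprema $\sigma$ and $\sigma'$, and suppose that $\sigma>\sigma'$.

Assume first that $\sigma\ne0$. Choose $\beta>0$ with $3\beta<\min\{|\sigma|,\sigma-\sigma'\}$. For small $\eta$, dilating (2.3) gives hypersurfaces $\Gamma^s$, for $|s-\sigma|\le\beta$, on which $s-\beta<\Lambda\le s$ and $\vec H\cdot\nu<0$ in $B$. Lower $s$ slowly from $\sigma+\beta$ to $\sigma-\beta$. Since the flow is ancient, this process can end at any chosen time. By (F2) we get $\Lambda\le\sigma-\beta$ at all times, a contradiction.

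Now assume that $\sigma=0$. Translate both the flow and the ball by a small vector $Z$. The boundary supremum stays negative, so the first case gives $\Lambda(X+Z)\le0$ on the flow in $B$. But the flow accumulates at some $X_*\in\mathbf C$, and there are arbitrarily small $Z$ with $\Lambda(X_*+Z)>0$. ∎

The next lemma shows that the leaf seen at the vertex is determined from far away.

**Lemma 2.5.** *Let $R_k\to\infty$ and $T_k/R_k^2\to\infty$. Let $\mathcal M_k$ be flows of bounded entropy with $|\Lambda|\le C$ in $B_{R_k}\times(-T_k,0)$. Suppose they are graphical on $\{R_k/2<r<R_k\}$ and that $\Lambda\to\sigma$ uniformly there. Then $\Lambda\to\sigma$ uniformly on $\mathcal M_k\cap P_{R_k}$, and $\mathcal M_k$ converges to the static flow $S_\sigma$ with multiplicity one.*

*Proof.* By Lemma 2.1 the flows are graphical on $\{r_1\le r\le R_k\}$ from the time $t_k=-T_k+R_k^2$ on, with $r_1$ fixed and large. Let $h_\sigma$ be the graph function of $S_\sigma$. The bounded function $w=r^{-\gamma}(u_k-h_\sigma)$ solves a linear equation whose scaled coefficients differ from those of $\mathcal H$ by $O(r^{-\kappa})$. Consider
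$$o(1)+C_1(r_1/r)^{1/2}+C_1e^{-(t-t_k)/R_k^2}\,(2-r^2/R_k^2).$$
Each term is a supersolution of $\mathcal H$, and by (2.2) the second absorbs the coefficient errors. For large $C_1$ the sum dominates $|w|$ on the parabolic boundary of $\{r_1\le r\le 3R_k/4,\ t\ge t_k\}$, and hence inside.

It follows that $|\Lambda-\sigma|\le o(1)+Cr^{-1/2}$ for $r\ge r_1$ and $t>-T_k/2$. By Lemma 2.4 on large balls, $\Lambda\equiv\sigma$ on any limit of translates of $\mathcal M_k$ by times in $[-R_k^2,0]$. The conclusions follow from (F1) and (F3). ∎

**Lemma 2.6.** *For $0<a<1$ there is a smooth positive function $\Phi_a$ on $\mathbb R^{n+1}\setminus\{0\}$, homogeneous of degree $\gamma-a$, with $L\Phi_a\le-c\,r^{-2}\Phi_a$ on every leaf, including $\mathbf C$.*

*Proof.* On $S_\pm$, solve $\operatorname{div}(J^2\nabla\varphi)=-J^2r^{-2-a}$ with $\varphi$ invariant and tending to zero at infinity. Since $a<m-2$, the function $\varphi$ is positive and asymptotic, with derivatives, to a multiple of $r^{-a}$. Normalize $J\varphi$ to be asymptotic to $r^{\gamma-a}$, and interpolate far out so that it equals $r^{\gamma-a}$. By (2.2) the strict inequality survives. The homogeneous extension equals $r^{\gamma-a}$ near $\mathbf C$, so it is smooth. ∎

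### 2.3. The linearized equation

Let $\phi_j$ be an orthonormal basis of eigenfunctions of $-\Delta_\Sigma$. Write the eigenvalues as $\alpha_j(\alpha_j+m-2)$ with $\alpha_j\ge0$. A *mode of degree $d$* is a solution of $\mathcal Hv=0$ which is a finite sum of terms $c\,r^{\alpha_j+2k}t^l\phi_j$ with $\alpha_j+2k+2l=d$.

The link is a product of round spheres, and its eigenvalues are
$$(n-1)\Big(\frac{k(k+p-1)}p+\frac{l(l+q-1)}q\Big),\qquad k,l\ge0.$$
The lowest three are $0$, $n-1$ and $2(n-1)$, with exponents $0$, $-\gamma$ and $\kappa$. So the modes of degree at most $\kappa$ are spanned by
$$1,\qquad r^{-\gamma}Z\cdot\nu,\qquad \psi=t+\frac{r^2}{2m},\qquad r^{-\gamma}(\Omega X)\cdot\nu,\tag{2.4}$$
where $Z\in\mathbb R^{n+1}$ and $\Omega$ is skew-symmetric. Their degrees are $0$, $-\gamma$, $2$ and $\kappa$. The second family comes from translations and the last from rotations. Note that $-\gamma\le2$, with equality only for $n=7$.

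**Lemma 2.7.** *Suppose that $\mathcal Hv=0$ and $|v|\le r^{-1/2}$ on $P_1\setminus\{r=0\}$. For each $\mu\ge0$ there is a sum $v_0$ of modes of degree less than $\mu$, with coefficients bounded by $C_\mu$, such that $|v-v_0|\le C_\mu\rho^\mu$ on $P_{1/2}$.*

*Proof.* By separation of variables, the heat kernel of $\mathcal H$ for the measure $r^{m-1}dr\,d\omega$ is
$$\sum_j\frac{(rr')^{1-m/2}}{2t}\,e^{-(r^2+r'^2)/4t}\,I_{\alpha_j+m/2-1}\Big(\frac{rr'}{2t}\Big)\phi_j(\omega)\phi_j(\omega').\tag{2.5}$$
Let $\chi$ be a cutoff equal to $1$ on $P_{3/4}$ and depending only on $t$ near $r=0$. Then $\chi v$ is the heat potential of $\mathcal H(\chi v)$. Indeed, their difference vanishes, by comparison with small multiples of $r^{-3/4}+\psi+1$.

The source vanishes on $P_{3/4}$. Expand (2.5) in $r$ and $t$ near the origin, using the power series of $I_\alpha$ and the bound $I_\alpha(z)\le(z/2)^\alpha e^z/\Gamma(\alpha+1)$. This gives the claim for small $\rho$, with homogeneous terms which are modes. The same representation bounds $v$ on the rest of $P_{1/2}$. ∎

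**Lemma 2.8.** *Let $0<\delta<1$ and $\mu\ge0$, and let $\mu'\in[\mu-\delta/4,\mu)$ not be the degree of a mode. Suppose that on $D=\{r\ge\rho^{1-\delta},\ \rho\ge R_0\}$,*
$$|v|+r|\nabla v|\le C\rho^\mu(\rho/r)^{1/4},\qquad|\mathcal Hv|\le C\rho^{\mu-\delta}(\rho/r)^{1/4}r^{-2}.$$
*Then $v=v_0+O(\rho^{\mu'})$ in the outer region, where $v_0$ is a sum of modes with degrees in $(\mu',\mu]$.*

*Proof.* Cut $v$ off along the boundary of $D$ to obtain $\tilde v$. Where $r$ is comparable to $\rho^{1-\delta}$, the ratio $(r/\rho)^{1/4}$ is comparable to $\rho^{-\delta/4}$. So $g=\mathcal H\tilde v$ satisfies $|g|\le C\rho^{\mu'}(\rho/r)^{1/2}r^{-2}$.

Split $g=\sum_{k\ge0}g_k$, with $g_k$ supported where $\rho$ is comparable to $2^k$. Let $w_k$ be the heat potential of $g_k$. By (2.2), $|w_k|\le C2^{k\mu'}(2^k/r)^{1/2}$. Also $\mathcal Hw_k=0$ for $\rho\le c2^k$. Let $p_k$ be the sum of the modes of $w_k$ of degree less than $\mu'$, given by Lemma 2.7; it is zero if $\mu'<0$. For some $\mu^-<\mu'<\mu^+$,
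$$|w_k-p_k|\le C2^{k\mu'}\begin{cases}(\rho/2^k)^{\mu^+},&\rho\le c2^{k-1},\\ (2^k/r)^{1/2}+(\rho/2^k)^{\mu^-},&\text{otherwise.}\end{cases}$$
Since $\mu'>-1/2$, the sum $w=\sum(w_k-p_k)$ is $O(\rho^{\mu'}(\rho/r)^{1/2})$ for $\rho\ge1$.

Now $\mathcal H(\tilde v-w)=0$, and $|\tilde v-w|\le CR^\mu(R/r)^{1/2}$ on $P_R$. Applying Lemma 2.7 on $P_R$ and letting $R\to\infty$ shows that $\tilde v-w$ is a sum of modes of degree at most $\mu$. ∎

### 2.4. Closeness to the cone at successive scales

Define
$$e(R)=\min_{O\in SO(n+1)}R^{-\kappa}\sup_{O\mathcal M\cap P_R}|\Lambda|.$$
We call $\mathcal M$ *graphical at scale $R$* if some rotation of it is graphical on $P_R\cap\{r>R/2\}$. In what follows a bound on the entropy is fixed.

**Proposition 2.9.** *There are $E>1$ and $\varepsilon_1>0$ with the following property. If $\mathcal M$ is graphical at scale $ER$ and $e(ER)\le\varepsilon_1$, then it is graphical at scale $R$, and*
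$$e(R)\le\tfrac12\max\{e(R/E),\,e(ER)\}.$$

*Proof.* The first claim is Lemma 2.1. Fix a large $E$. Suppose that the inequality fails at $R=1$ for flows $\mathcal M_k$ with $e_k(E)\to0$, and put $\delta_k=e_k(1)\to0$.

Rotate optimally at scale $E$. Then $v_k/\delta_k$ subconverges to a solution of $\mathcal Hv=0$ on $P_{E/2}\setminus\{r=0\}$, with $|v|\le2E^\kappa$. By Lemma 2.7 and (2.4), there is $\alpha>0$ such that
$$v=v_{\rm low}+v_{\rm rot}+O(E^{-\alpha}\rho^{\kappa+\alpha}).$$
Here $v_{\rm low}$ consists of modes of degree at most $2$, and $v_{\rm rot}$ is a rotation mode. Further rotations of size $O(\delta_k)$ remove $v_{\rm rot}$.

Next we use $e_k(1/E)<2\delta_k$. The optimal cone at scale $1/E$ is within $O(\delta_k)$ of $\mathbf C$. So $|v-v_{\rm rot}'|\le2E^{-\kappa}$ on $P_{1/E}$ for some rotation mode $v'_{\rm rot}$. By linear independence, the coefficients of degree $d$ in $v_{\rm low}$ are at most $CE^{d-\kappa}$. Hence
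$$|v|\le C(E^{2-\kappa}+E^{-\alpha})\le\tfrac1{20}\quad\text{on }P_2,$$
provided $E$ was chosen large.

On $\mathcal M_k\cap P_2$ we have $|\Lambda|\le C_E\delta_k$. Choose $j$ with $2^{-j}C_E\le1/4$, and apply Lemma 2.2 with a fixed radius $\theta$ satisfying $jK_0\theta^2\le1$. It gives $|\Lambda|\le\delta_k/2$ on $\mathcal M_k\cap P_1$ for large $k$. This contradicts the definition of $\delta_k$. ∎

We topologize flows on $t<0$ by weak convergence of their spacetime measures.

**Corollary 2.10.**

1. *The rotations of the static flow $\mathbf C$ have a neighborhood $\mathcal U$ whose closure contains no other self-similar flow.*
2. *If one blow-down of a flow is $\mathbf C$, then $|\Lambda|\le C\rho^{\kappa-\alpha}$ on the flow for $\rho\ge1$, for some $\alpha>0$.*
3. *If one tangent flow at $(0,0)$ is $\mathbf C$, then $|\Lambda|\le C\rho^{\kappa+\alpha}$ on the flow for small $\rho$.*

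*In (2) and (3) the flow is graphical at all large, respectively all small, scales.*

*Proof.* A flow close to $\mathbf C$ satisfies the hypothesis of Proposition 2.9, by (F1). If it is self-similar then $e$ is constant, so $e=0$. This proves (1).

The set of blow-downs is connected, so by (1) it consists of rotations of $\mathbf C$. Hence $e_j=e(E^j)\to0$, and $e_j\le\frac12\max\{e_{j-1},e_{j+1}\}$ for large $j$. If $e_j>e_{j-1}/2$ for one such $j$, the sequence at least doubles at every later step, which is impossible. So $e_j\le C2^{-j}$. The optimal cones at consecutive scales differ by $O(e_j+e_{j+1})$. They therefore converge to $\mathbf C$ at the same rate, which proves (2). The proof of (3) is the same, with $e_j=e(E^{-j})$. ∎

## 3. Proof of Theorem 1.1

We first find the asymptotics of an arbitrary ancient flow with blow-down $\mathbf C$. They will be used again in Section 4.

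**Proposition 3.1.** *Let $\mathcal M$ be a flow on $(-\infty,0)$ with blow-down $\mathbf C$. After a translation in space, one of the following holds.*

*(a) $\mathcal M$ is the static flow $S_s$ for some $s\in\mathbb R$.*

*(b) There are $b\ne0$ and $\delta>0$ such that $|\Lambda|\le C\rho^2$ for $\rho\ge1$ and, in the outer region,*
$$v=b\psi+O(\rho^{2-\delta}),\qquad v_t=b+O(\rho^{-\delta}).\tag{3.1}$$

*Proof.* Suppose that $|\Lambda|\le C\rho^\mu$ with $0\le\mu\le\kappa-\alpha$. By Corollary 2.10 this holds for $\mu=\kappa-\alpha$. Fix $\delta\le\alpha/4$, smaller than $1$ and than the gaps between distinct degrees in (2.4).

By Lemma 2.1 the flow is graphical on the set $D$ of Lemma 2.8. There $\|u\|\le C\rho^\mu r^\gamma$ and $\|u\|/r\le C\rho^{-\delta}$. By (2.1), Lemma 2.8 applies. It gives $v=v_0+O(\rho^{\mu'})$ in the outer region, where we may take $\mu'\le\mu-\delta/5$ and $v_0$ has a single degree.

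Translating the flow by $Z$ changes $u$ by $Z\cdot\nu+O(|Z||\nabla u|+|Z|^2/r)$. So any translation mode in $v_0$ can be removed, at the cost of an error $O(\rho^{\mu-1})$ in $v$.

If nothing remains of $v_0$, Corollary 2.3 gives $|\Lambda|\le C\rho^{\mu'}$, and we repeat the argument. After finitely many steps we reach one of two cases.

In the first case $v_0=b\psi$ with $b\ne0$. Corollary 2.3 gives $|\Lambda|\le C\rho^2$, and Schauder estimates give the bound on $v_t$. After decreasing $\delta$, this is (b).

In the second case $v=s+o(1)$ in the outer region, for a constant $s$ which may be zero. Corollary 2.3 shows that $\Lambda$ is bounded. For $t_k\to-\infty$, apply Lemma 2.5 on the time interval $(2t_k,t_k)$ with $R_k=\theta_k|t_k|^{1/2}$, where $\theta_k\to0$ slowly. It follows that $\Lambda\to s$ uniformly as $\rho\to\infty$. The maximum principle gives $\Lambda\equiv s$, and (F3) gives (a). ∎

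**Lemma 3.2.** *Suppose that (b) holds. Then $\mathcal M$ is smooth for $t\ll0$, and $|t|^{-1/\kappa}M_t\to S_{-b}$ locally smoothly as $t\to-\infty$. For $t\ll0$, the normal velocity has the sign of $b$, and*
$$(\partial_t-\Delta-|A|^2)\Phi_a\ge c\,r^{-2}\Phi_a.\tag{3.2}$$

*Proof.* Let $t_k\to-\infty$, and let $\theta_k\to0$ slowly. Consider the ball of radius $\theta_k|t_k|^{1/2}$, during a time interval of length $\theta_k|t_k|$ ending at $t_k$. There $\Lambda/|t_k|$ is bounded, and by (3.1) it tends to $-b$ on the outer half of the ball. Dilate by $|t_k|^{-1/\kappa}$. Since $\kappa>2$, the radius tends to infinity, and Lemma 2.5 gives the convergence.

For $r\ge K|t|^{1/\kappa}$, Lemma 2.1 shows that the flow is graphical with $\|u\|/r\le CK^{-\kappa}+o(1)$. So for $t\ll0$ the flow is smooth, and near every point it is as close as we like, at scale $r$, to a static leaf. Lemma 2.6 then gives (3.2).

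Inequality (3.2) yields a comparison principle. Fix exponents $k<k'$. If $\theta$ is small, then $|t|^k\Phi_a$ and $|t|^{k'}\Phi_a$ are supersolutions on $\{r\le\theta|t|^{1/2}\}$. Let $\zeta$ solve the linearized equation there, with $\zeta=o(|t|^{k'}\Phi_a)$ as $t\to-\infty$. For $C\ge0$, comparison with $C|t|^k\Phi_a+\eta|t|^{k'}\Phi_a$, followed by $\eta\to0$, shows that
$$\zeta\le C|t|^k\Phi_a\ \text{ on }\{r=\theta|t|^{1/2}\}\quad\Longrightarrow\quad\zeta\le C|t|^k\Phi_a\ \text{ on }\{r\le\theta|t|^{1/2}\}.\tag{3.3}$$

The normal velocity $V$ solves the linearized equation, and $|V|\le C/r$. By (3.1), $bV>0$ in the outer region. Apply (3.3) to $-bV$ with $C=0$, and then the strong maximum principle. ∎

We now construct $\mathcal N^+$. A hypersurface $\{|y|=U(|x|,t)\}$ moves by mean curvature if, with $\xi=|x|$,
$$U_t=\frac{U_{\xi\xi}}{1+U_\xi^2}+\frac p\xi U_\xi-\frac qU.\tag{3.4}$$
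By the maximum principle, $U_\xi\ge0$ is preserved, and $U_\xi$ stays bounded on bounded time intervals while $U$ is bounded away from zero. So a solution with bounded nonnegative slope stays smooth until it reaches the origin.

Let $\chi(r)$ be smooth and nondecreasing, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$. For small $\varepsilon>0$, take the hypersurface which equals $S_\varepsilon$ in $B_1$ and is the graph of $(1-2\chi)h_\varepsilon$ outside. It has the form above, with bounded nonnegative slope. Let $\mathcal M^\varepsilon$ be its flow, and let $t_\varepsilon\le\infty$ be the time at which it reaches the origin.

Comparison with the leaves gives $|\Lambda|\le C\varepsilon$ on $\mathcal M^\varepsilon$. While the flows exist, $v_\varepsilon/\varepsilon$ therefore converges away from the origin to the bounded solution of $\mathcal H\bar v=0$ with initial data $1-2\chi$. By (2.5),
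$$\bar v(0,t)=c\int_0^\infty\big(1-2\chi(\sqrt t\,\xi)\big)\xi^{m-1}e^{-\xi^2/4}\,d\xi.$$
Hence $\bar v_t(0,t)<0$ for $t>0$, and $\bar v(0,t)\to-1$ as $t\to\infty$.

*Step 1: the times $t_\varepsilon$ stay in a compact subset of $(0,\infty)$.* For a short fixed time, $\Lambda\ge\varepsilon/2$ on $\partial B_{1/2}$. By the maximum principle the same holds inside, which gives the lower bound.

Choose $t_1$ with $\bar v(0,t_1)<0$, and suppose that $t_\varepsilon>t_1$ along a sequence. Apply Lemma 2.5 after dilating by $\varepsilon^{-1/\kappa}$. Use balls of radius $\theta_\varepsilon$ and time intervals of length $\theta_\varepsilon$ ending at $t_1$, where $\theta_\varepsilon\to0$ slowly. The rescaled slices converge to a dilate of $S_-$. That hypersurface crosses $\{y=0\}$ transversally, which contradicts $U>0$.

*Step 2: an ancient limit.* Pass to a sequence with $t_\varepsilon\to t_*$, and translate $t_\varepsilon$ to time zero. Put $e_j=e(E^{-j}R_0)$ for a small fixed $R_0$. Then $e_0\le C\varepsilon$.

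The function $\bar v$ is radial, rotation modes have mean zero on $\Sigma$, and $\bar v_t(0,t_*)\ne0$. So for each fixed $j$,
$$\liminf_{\varepsilon\to0}e_j/\varepsilon\ge cE^{j(\kappa-2)},$$
with $c>0$ independent of $j$. Hence $e_j>e_{j-1}/2$ for some $j$ bounded independently of $\varepsilon$.

By Proposition 2.9, from that index on the sequence at least doubles at each step, until the first index $j_\varepsilon$ with $e_{j_\varepsilon}>\varepsilon_1$. Clearly $j_\varepsilon\to\infty$. Rescale so that $E^{-j_\varepsilon}R_0$ becomes $1$, and pass to a limit $\mathcal M$. This flow is ancient and $G$-invariant. It satisfies $e(E^j)\le2^{1-j}\varepsilon_1$ and is graphical at scale $E^j$ for all $j\ge1$. Its blow-down is therefore $\mathbf C$.

*Step 3: identification of the limit.* If $\mathcal M$ were static, $G$-invariance would force it to be an untranslated leaf $S_s$. The case $s=0$ contradicts $e_{j_\varepsilon}>\varepsilon_1$. The case $s\ne0$ is impossible because the approximating flows reach the origin. So case (b) of Proposition 3.1 holds.

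The approximating flows avoid $\{y=0\}$, so Lemma 3.2 forces $b<0$. An early slice of $\mathcal M$ is then a graph $|y|=U(|x|)$ with bounded nonnegative slope and with $U_t<0$. Continue it by (3.4). The inequality $U_t<0$ is preserved. By (F4) the solution agrees with $\mathcal M$ while it is smooth, so it reaches the origin in finite time.

Translate that time to zero and dilate so that $b=-1$. This is $\mathcal N^+$. Property (2) is Lemma 3.2. Property (3) holds because $U(0,t)>0$, while $v\to-\infty$ at spatial infinity by (3.1). ∎

## 4. Proof of Theorem 1.2

The remaining point is that $b$ determines the flow.

**Proposition 4.1.** *Two flows which satisfy (3.1) with the same $b\ne0$ agree for $t\ll0$, after a translation in space and time.*

*Proof.* We may discard any bounded final interval of time. By Lemma 3.2 and its proof, $M_t^2$ is a normal graph over $M^1_t$ for $t\ll0$. The graph function $\zeta$ satisfies $\|\zeta\|/r\to0$ uniformly as $t\to-\infty$. It solves a linear equation whose scaled coefficients tend uniformly to those of $\partial_t-\Delta-|A|^2$. So (3.2) and (3.3) hold for this equation as well. Where both flows are graphical, the size of $\zeta$ is comparable to that of $u_2-u_1$.

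Put $w=v_2-v_1$, and suppose that $w=O(\rho^\mu)$ in the outer region. By (3.1) this holds for some $\mu<2$. From (3.3) we obtain, for every $a\in(0,1)$ and $t\ll0$,
$$|\zeta|\le C_a\,\rho^{\mu+a}\,\Phi_a.\tag{4.1}$$

Suppose that $\mu\ge0$, and fix a small $\delta\le(\kappa-2)/4$. On the set $D$ of Lemma 2.8 we have $\|u_i\|/r\le C\rho^2r^{-\kappa}\le C\rho^{-\delta}$. Combining (4.1) for $a=1/4$ with Schauder estimates and (2.1), we see that $w$ satisfies the hypotheses of Lemma 2.8. Thus $w=w_0+O(\rho^{\mu'})$ in the outer region, with $\mu'\le\mu-\delta/5$.

Since $\mu<2$, the term $w_0$ is zero, a translation mode or a constant. We remove it as follows.

- A translation mode occurs only if $n\ge8$. Translating $\mathcal M^2$ by $Z$ changes $v_2$ by $r^{-\gamma}Z\cdot\nu+O(\rho)$, and $1<-\gamma$.
- By (3.1), replacing $\mathcal M^2_t$ with $\mathcal M^2_{t+\tau}$ changes $v_2$ by $b\tau+O(\rho^{-\delta'})$ for some $\delta'>0$. Since $b\ne0$, this removes any constant.

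Both operations preserve (3.1), possibly with a smaller exponent in the error. After finitely many steps, $w=O(\rho^\mu)$ in the outer region for some $\mu<0$.

Now take $a<|\mu|$ in (4.1). Then $\zeta/\Phi_a\to0$ as $\rho\to\infty$. Since $\Phi_a$ is a positive supersolution on the whole flow for $t\ll0$, the maximum principle gives $\zeta\equiv0$. ∎

Let $\mathcal M$ be as in Theorem 1.2. Apply Proposition 3.1 on $(-\infty,t_1)$, for each $t_1$ in its interval of existence. In case (a) the flow is static.

In case (b), dilation by $\lambda$ multiplies $b$ by $\lambda^{\kappa-2}$, so we may assume $b=\mp1$. By Proposition 4.1, a translate of $\mathcal M$ agrees with $\mathcal N^\pm$ for $t\ll0$. By (F4) it continues to agree with it until time zero. This proves Theorem 1.2. ∎

*Proof of Corollary 1.3.* The flows $\mathcal N^\pm$ cannot be continued smoothly, since a smooth $G$-invariant hypersurface cannot contain the origin. As $t\to-\infty$ they leave every ball, by Theorem 1.1(2). Finally, every translate of $\mathcal N^\pm$ meets both sides of $\mathbf C$. Indeed, $\psi$ changes sign in the outer region, and translation modes have mean zero on $\Sigma$. ∎

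## 5. Proof of Theorem 1.4

Assume that $X_0=0$. Statement (1) follows from Corollary 2.10(3) and Lemma 2.1.

For (2), let $\Theta_k(R)$ be the Gaussian density ratio at scale $R$ about $(X_k,t_k)$. Let $\Theta_{\mathbf C}>1$ be the density of the cone. By compactness and Huisken's monotonicity formula, there is a small $\eta\in(0,\Theta_{\mathbf C}-1)$ with the following property. If the density ratios of a flow are within $\eta$ of $\Theta_{\mathbf C}$ at all scales in $[\eta R,R/\eta]$, then its rescaling at scale $R$ does not lie on $\partial\mathcal U$. Otherwise, letting $\eta\to0$ would produce a self-similar flow on $\partial\mathcal U$.

Put
$$\sigma_k=\sup\{R\le R_0:\Theta_k(R)\le\Theta_{\mathbf C}-\eta\},\qquad s_k=\max\{\sigma_k,r_k\},$$
with $R_0$ small and fixed. Then $0<\sigma_k\to0$. For large $k$, the rescaling about $(X_k,t_k)$ at scale $R_0$ lies in $\mathcal U$. By continuity in the scale, so do the rescalings at all scales in $[\sigma_k/\eta,R_0]$.

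Let $\mathcal M'$ be a limit of the rescalings at scale $s_k$. Its blow-downs lie in the closure of $\mathcal U$, so they are rotations of $\mathbf C$. Theorem 1.2 therefore applies to $\mathcal M'$.

**Lemma 5.1.** *The flow $\mathcal M'$ is static.*

*Proof.* Pass to a subsequence, and let $\tau=\lim(T-t_k)/s_k^2$.

Suppose that $\tau<\infty$. We claim that $|X_k|/s_k$ is bounded. If not, the rescalings about $(X_k,t_k)$ at scale $|X_k|$ converge to a static cone whose vertex is at distance $1$ from the base point. Its density ratios about the base point are less than $\Theta_{\mathbf C}-\eta$ at small scales, contrary to the choice of $\sigma_k$.

So the images of $(0,T)$ subconverge to a point about which $\mathcal M'$ has density ratios at least $\Theta_{\mathbf C}$. They are also at most $\Theta_{\mathbf C}$, because of the blow-down. Hence $\mathcal M'$ is self-similar, and it is a static cone.

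Suppose now that $\tau=\infty$ and that $\mathcal M'$ is not static. After normalizing, we may assume that it is eternal and agrees with $\mathcal N^+$ for $t<0$. Apply Proposition 3.1 on $(-\infty,2)$. For large $K$, the flow is graphical near $\partial B_K$ during $[-2,1]$, with $u_t<0$. Define the discs
$$D_1=\{y=0\}\cap\bar B_K,\qquad D_2=\{x=0\}\cap\bar B_K.$$
Then $M'_{-1}$ misses $D_1$.

We claim that $M'_1$ misses $D_2$. For small $Z$, the sets $M'_{t+1}$ and $N^+_t+Z$ are disjoint in $\bar B_K$ at $t=-2$. They are also disjoint on $\partial B_K$ for $-2\le t<0$. By (F2),
$$M_1'\cap\bar B_K\subset\{|y|\le U(|x|,0)\}+Z\qquad\text{for all small }Z.$$
Since $U(0,0)=0$, the claim follows.

For large $k$, the smooth embedded approximating flows have the same properties. They miss $D_1$ at time $-1$, they miss $D_2$ at time $1$, and they are graphical near $\partial B_K$ in between. The flow is an isotopy, which carries $D_1$ to a disc with the same boundary, disjoint from the slice at time $1$. The spheres $\partial D_1$ and $\partial D_2$ are linked in $\partial B_K$, so this disc meets $D_2$.

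Thus $\partial D_1$ and $\partial D_2$ can be joined in $\bar B_K$ without crossing the slice at time $1$. But they can also be joined in $\partial B_K$ by an arc which crosses it exactly once. This is impossible for a properly embedded hypersurface in a ball. ∎

If $s_k/r_k$ is bounded, the limit at scale $r_k$ is a dilate of $\mathcal M'$. Otherwise we may assume $s_k=\sigma_k$. The base point of $\mathcal M'$ then has density at most $\Theta_{\mathbf C}-\eta$, so it is not the vertex of a cone. By (F1) the convergence near that point is smooth, and the limit at scale $r_k$ is a hyperplane or is empty. This proves (2).

For (3), choose $(X_k,t_k)$ to maximize $|A|$ on $\bar B_{r_0}\times[0,T-1/k]$, with $r_0$ small. By (1) these points tend to $(0,T)$. Rescaling by the maximum gives a smooth nonflat limit, and (2) identifies it. ∎

## 6. Concluding Remarks

The essential use of the quadratic cone is the list (2.4). A general strictly stable minimizing cone can have further modes of degree below $\kappa$. One should then expect a larger finite-dimensional family of ancient flows, not all of them mean convex. We have not treated such cones, nor blow-downs of higher multiplicity.

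Corollary 1.3 supports the suggestion in [MP] that only an unstable minimal hypersurface can be the backward limit of a nonstatic flow. On the other hand, Theorem 1.1 shows that stability does not prevent an ancient flow from shadowing a family of minimal hypersurfaces whose scale tends to infinity. The uniqueness conjectures of [MP] about the catenoid concern a blow-down of multiplicity two, and they are not addressed here.

Lemma 5.1 uses smoothness only to rule out a change of topology. For a weak flow this obstruction disappears. It would be interesting to know whether infinitely many neck pinches modelled on $\mathcal N^\pm$ can accumulate at a singularity with tangent flow $\mathbf C$.
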